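# Canonical singularities and homological mirror symmetry in codimension one for affine log Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a smooth affine log Calabi–Yau variety with maximal boundary. We prove that Y = Spec SH⁰(X) is normal and irreducible, with canonical singularities. When X is the interior of a positive Calabi–Yau pair, we prove homological mirror symmetry over the whole smooth locus of Y, up to a Brauer class whose index divides a topological invariant of X. No Lagrangian section, torus chart or cluster structure is assumed.

## 1. Results

Let X be a smooth connected complex affine variety of dimension n, with a nowhere vanishing algebraic volume form Ω. We assume throughout that X is *log Calabi–Yau with maximal boundary*. This means that, on a simple normal crossings (snc) compactification (M,D), the form Ω has at most simple poles, Ω^m spans H⁰(m(K_M+D)) for all m ≥ 1, and n polar components meet at some point.

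Let k be a field of characteristic zero, and put R = SH⁰(X;k) and Y = Spec R.

**Theorem A.** *Y is a normal, geometrically irreducible variety of dimension n. It has trivial canonical sheaf and canonical, hence rational, singularities.*

Let γ ∈ H_n(X;ℤ) be the class of a small torus around a point where n polar components meet. It is not torsion, since ∫_γ Ω ≠ 0. Let d ≥ 1 generate the group ⟨Hⁿ(X;ℤ), γ⟩. Let 𝒲(X) be the wrapped Fukaya category, and let Y° be the smooth locus of Y. By Theorem A, Y∖Y° has codimension at least two.

**Theorem B.** *Suppose also that X = M∖D for a positive Calabi–Yau pair: M is smooth and projective, and D is an snc anticanonical divisor supporting an ample divisor with positive coefficients. Then there is a class α ∈ Br(Y°), of index dividing d, and an equivalence*

$$\operatorname{Perf}\mathcal W(X)|_{Y^\circ}\simeq D^b\mathrm{Coh}(Y^\circ,\alpha).$$

*In particular, if Y is smooth then Perf 𝒲(X) ≃ DᵇCoh(Y,α). If d = 1 there is no twist.*

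The left side is the base change of the R-linear category Perf 𝒲(X) to Y°.

### Previous results

Building on [GP], Pomerleano [P] proved for positive pairs that R is finitely generated and that wrapped Floer groups are finite R-modules. He showed that Y is Gorenstein and Du Bois. He obtained mirror symmetry over the smooth locus *assuming* a homological section, that is, a Lagrangian whose wrapped Floer algebra is R. He asked whether R is a normal domain, calling this perhaps the most important question, and whether its singularities are rational. Theorem A answers both questions. Theorem B removes the section hypothesis.

Homological mirror symmetry is known for affine log Calabi–Yau surfaces with maximal boundary [HK, V]. In higher dimensions it is known for special families, notably large classes of cluster varieties [GL, HS].

For the enumerative mirror algebra, Keel, White and Yu [KWY] prove that the fibres over the structure torus are normal and log canonical, and conjecture canonical singularities. For his formal-loop analogue of SH⁰, Budur [B] proves semi-log-canonicity and conjectures normality. I know of no general identification of either algebra with SH⁰.

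I do not describe 𝒲(X) over the singular points of Y, and I do not prove that d is always 1.

### Method

Every polarized compactification of X filters R, with a Stanley–Reisner ring as associated graded. We use all compactifications at once. A non-normal or non-canonical singularity of Y would produce a nonzero, nonpositive convex function on the skeleton of X (§4). The minimal model program on the side of X shows that no such function exists (§3).

For Theorem B, a count of chords gives an object of nonzero rank over Y. The Calabi–Yau property then forces the endomorphism algebra of a generator to be Azumaya over Y° (§6).

## 2. Compactifications

A *polarization* of a normal projective compactification (M,D), with D = ΣD_i = M∖X, is an ample ℚ-divisor L = Σκ_iD_i with all κ_i > 0.

For snc M, let Δ_M be the dual complex of the polar components of Ω. The monomial valuations along their strata form the cone over Δ_M. As a set of valuations this is independent of M. We call it Sk, with integer points Sk(ℤ). Write e_i for the valuation of D_i, and put κ_L(v) = v(L).

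A *model* is a polarizable snc compactification with Δ_M simplicial. Any two models are dominated by a third. A function on Sk is *PL* if it is rational linear on the cones of some model.

A *minimal model* is a polarizable compactification such that (M,D) is dlt, div Ω = −D, every D_i is ℚ-Cartier, and the dual complex is simplicial. We use the following known facts about minimal models.

* **(a)** Every stratum S is normal and contains a 0-stratum. If B_S is the reduced union of the smaller strata, then (S,B_S) is dlt and K_S+B_S ∼ 0. A 1-stratum is a ℙ¹ containing exactly two 0-strata [K, Ch. 4].
* **(b)** The pair is snc near every 1-stratum [NXY, §4].
* **(c)** The dual complex and its links are rational homology spheres [KX, 31–33], [P, §5.3].
* **(d)** The pair (M,D−εL) is klt log Fano. Hence nef divisors are semiample, flips exist, and there are finitely many ample models, with rational polyhedral nef cones [BCHM].

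**Lemma 1.** *For every model there is a minimal model giving the same decomposition of Sk into cones.*

*Proof.* Write K_M+D ∼ E, where E ≥ 0 is supported on the non-polar components. Since K_M+D = K_M+(D−εL)+εL, [BCHM] applies. The (K_M+D)-MMP with scaling of L terminates, and it has only finitely many possible outputs M₁ as L varies.

The MMP is an isomorphism away from E, so it preserves X and the generic points of the polar strata. On M₁ the transform of E is semiample of Iitaka dimension zero, so it vanishes. The transform L₁ of L is nef and big, hence semiample.

For general L, every small perturbation of L₁ by boundary divisors is still nef. A curve with L₁-degree zero therefore has degree zero on every D_i. It lies in every D_i that it meets, so it lies in the boundary and misses all 0-strata. Contract these curves using L₁. The D_i descend to ℚ-Cartier divisors, and the result is the required minimal model. ∎

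## 3. A Liouville theorem on the skeleton

In §§3–4 we assume n ≥ 3.

Call a continuous function on Sk *convex* if it is convex on every maximal cone of every model. For nonzero f ∈ 𝒪(X), the function v ↦ −v(f) is convex. Taking the maximum over sections of a multiple of L shows that κ_L is convex. If φ is linear on the cones of a minimal model, put D_φ = Σφ(e_i)D_i.

Let C be a 1-stratum of a minimal model M. It corresponds to a wall ρ between two maximal cones σ_± = ρ + ℝ₊e_±. Embed σ₊∪σ₋ in N⊗ℝ, where the lattice N is generated by their n+1 rays with the relation

$$e_++e_-+\sum_{j\in\rho}(D_j\cdot C)e_j=0.$$

The next lemma is suggested by the toric structure along 1-strata found in [NXY].

**Lemma 2.** *Every nonempty open subcone of ρ meets the interior of a maximal cone τ ⊂ σ₊∪σ₋ of some model, whose linear structure is that of N.*

*Consequently, if φ is convex and linear on the cones of M, then D_φ·C ≥ 0.*

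*Proof.* Take a sufficiently large and divisible polarization L, and put ℓ = L·C. For m ∈ N^∨ put D_m = Σm(e_i)D_i, summed over the components meeting C. Then D_m·C = 0.

Let m run over 0 and a basis of N^∨. By Serre vanishing there is g_m ∈ H⁰(M,L−D_m) ⊂ 𝒪(X) whose restriction to C vanishes only at C∩D₊. At that point let z and y_j be equations for D₊ and the D_j ⊃ C. As a section, g_m equals a unit times z^ℓ modulo the y_j. Put

λ = κ_L − ℓ·(coefficient of e₊).

This function is linear on N and positive on ρ∖0.

Since ρ has dimension at least two, its lattice has a basis b₁,…,b_{n−1} lying in an arbitrarily narrow part of the given subcone, with b₁ arbitrarily long. Choose lattice points b_± ∈ e_±+ρ at bounded distance from b₁/2, with b₊+b₋ = b₁. Put

τ = ⟨b₊,b₋,b₂,…,b_{n−1}⟩ and τ_± = τ∩σ_±.

These cones are unimodular. The toric variety Z of the fan {τ₊,τ₋} is the blow-up of 𝔸ⁿ along a coordinate subspace of codimension two. Take τ so narrow that λ > 0 on τ∖0 and v(y_j) > ℓv(z) on τ₊∖0.

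By (b), this fan defines a smooth toroidal birational model U over a neighbourhood of C. It contains a curve C′ mapping isomorphically to C. By the choice of τ, the divisor of g_m near C′ is supported on the boundary, with orders given by the linear function m−λ.

The ratios g_m/g₀ therefore define a morphism from a neighbourhood of C′ to Z. It pulls each toric divisor back to the corresponding reduced boundary divisor, and maps C′ isomorphically onto the fibre over 0 ∈ 𝔸ⁿ. So it is étale along C′ and identifies the two formal neighbourhoods. If z₁,…,z_n are the pulled-back coordinates of 𝔸ⁿ, then

$$H^0(\widehat U_{C'},\mathcal O)=\mathbb C[[z_1,\dots,z_n]].\tag{1}$$

Write z_i = G_i/G, where G and the G_i are products of the g_m. Let f₁,…,f_r generate 𝒪(X). Multiply G and all G_i by a high power of g₀. Then 1/G and all f_j/G are regular near C′ and vanish on the boundary there. Let M̄ be the normalized closure of X under

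[G : G₁ : … : G_n : 1 : f₁ : … : f_r].

This is a polarizable compactification of X.

The birational map U ⇢ M̄ is regular near C′. It contracts C′ to a point q, and C′ is a connected component of the fibre. Compactify U and resolve the map away from C′. By Zariski's connectedness theorem, C′ is the whole fibre. By the theorem on formal functions, (1) is the completed local ring at q.

Thus M̄ is smooth at q, with boundary z₁⋯z_n = 0 and cone τ. Resolve M̄ away from q, then blow up strata not containing q until the complex is simplicial. This gives the required model.

Finally, convexity of φ across ρ∩τ is exactly the inequality D_φ·C ≥ 0. ∎

**Lemma 3.** *Let f be a birational contraction of a minimal model M. Suppose the vectors (D_i·Γ)_i, for contracted curves Γ, are positive multiples of one vector. If a contracted curve meets a 0-stratum, then f contracts a 1-stratum.*

*Proof.* Choose a stratum S, possibly M, of minimal dimension s that contains a contracted curve Γ through a 0-stratum p. Suppose s ≥ 2. Let g: S → T be the Stein factorization of f|_S.

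By minimality no component of B_S contains Γ. So all components are g-nef, and the components H₁,…,H_s through p are g-ample. Let F be the fibre of g through p. By minimality p is isolated in F∩H₁, so dim_p F = 1.

Suppose first that g is not birational. Its general fibre is then a smooth curve in the smooth locus of S, on which B_S ∼ −K_S has degree at most two. Every 0-stratum of S lies on a contracted curve in S. By the argument above, every component of B_S is therefore g-ample. Since the dual complex is simplicial, there are at least s+1 ≥ 3 components. This is a contradiction.

Now suppose that g is birational. For H = H₁ or H = H₁+H₂, write

−H ∼ K_S + (1−ε)(B_S−H) + ε(B_S−H).

Relative Kawamata–Viehweg vanishing gives R¹g_*𝒪(−H) = 0.

The case H = H₁ shows that F∩H₁ is connected, so it equals {p}. As H₁ is g-ample, dim F = 1. Hence R²g_* vanishes on coherent sheaves near g(p).

Let I be the image of 𝒪(−H₁−H₂) in 𝒪_Γ. It follows that H¹(Γ,I) = 0, so ℂ surjects onto H⁰(𝒪_Γ/I). This is impossible, because I ⊂ 𝔪_p². ∎

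The next result is a higher-dimensional counterpart of a theorem of Mandel for surfaces [Ma].

**Proposition 4.** *Let φ ≥ 0 be convex, and rational linear on the cones of a model. Then D_φ is semiample on some minimal model with the same cones.*

*Proof.* Start with the minimal model M given by Lemma 1. Each of the finitely many ample models in (d) determines a polyhedral cone of boundary divisors that are nef on it. Choose a general polarization L, so that the half-line D_φ+tL, for t > 0, avoids all faces of these cones of codimension at least two.

Decrease t from +∞. Suppose D_φ+tL stops being ample at t₀ > 0, and let f be the contraction defined by D_φ+t₀L. By the choice of L, the contracted curves have positively proportional intersection vectors. They satisfy D_φ·Γ < 0, so they lie in the boundary, because φ ≥ 0.

By Lemma 2 no 1-stratum is contracted. By Lemma 3 the exceptional locus contains no 0-stratum, and hence no stratum. In particular f is small.

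Perform the D_φ-flip. It is crepant for (M,D), and is an isomorphism on X and at the generic points of all strata. The new pair is therefore dlt with the same cones. Each D_i differs from a multiple of D_φ by a pullback under f, so it stays ℚ-Cartier. For t slightly below t₀, the divisor D_φ+tL is a polarization.

We have reached another minimal model and can continue. After finitely many steps D_φ is nef, hence semiample. ∎

**Theorem 5.** *A convex PL function ψ ≤ 0 on Sk is zero.*

*Proof.* Take a minimal model M on whose cones ψ is linear, and any polarization L. Choose c ≥ 0 so that ψ′ = ψ+cκ_L is nonpositive and vanishes at some vertex.

Suppose ψ′ ≠ 0. Since the dual complex is connected, there are adjacent vertices with ψ′(e_i) = 0 > ψ′(e_j). Then

$$D_{\psi'}\cdot D_i\cdot L^{n-2}<0.\tag{2}$$

For rational t > 0, the function φ = max(ψ′+tκ_L, 0) is convex and PL. It equals ψ′+tκ_L near e_i. Apply Proposition 4 to a subdivision on which φ is linear. We obtain m > 0 and f ∈ 𝒪(X) with −v(f) ≤ mφ(v) on Sk, and with equality at e_i.

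View f as a rational section of m(D_{ψ′}+tL) on M. It restricts to a nonzero rational section on D_i. This restriction can have poles only along the intersections D_i∩D_l. The inequality at v = e_i+εe_l, for small ε, excludes these poles. Hence

(D_{ψ′}+tL)·D_i·L^{n−2} ≥ 0.

Letting t → 0 contradicts (2).

So ψ is a multiple of κ_L for every polarization L. Polarizations form an open cone of dimension greater than one, so ψ = 0. ∎

## 4. A criterion for canonical singularities

Write ℂ[Δ_M] for the Stanley–Reisner ring. It has a basis x^v indexed by Sk(ℤ). The product x^u x^v is x^{u+v} if u and v share a cone of M, and is zero otherwise. We compare polarizations on different models by pulling them back to a common model.

**Theorem 6.** *Let R be a commutative ℂ-algebra. Suppose that each polarized model (M,L) gives an ascending multiplicative filtration of R, with weight function w_L: R∖0 → ℚ_{≥0}, such that:*

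* **(F1)** *gr_L R ≅ ℂ[Δ_M], with x^v in weight κ_L(v);*
* **(F2)** *w_{cL} = c·w_L for rational c > 0, and L ≤ L′ implies w_L ≤ w_{L′}.*

*Then Spec R is a normal irreducible n-fold with trivial canonical sheaf and canonical singularities.*

### 4.1. A valuation detecting a bad singularity

By Lemma 1, fact (c) and [BH, §5.6], ℂ[Δ_M] is Gorenstein, with canonical module generated in degree zero. For integral L it is the quotient ℛ/t of the Rees algebra ℛ = ⊕_a{w_L ≤ a}t^a. So ℛ is graded Gorenstein. It follows that R is finitely generated, reduced, connected and Gorenstein of pure dimension n, with ω_R = R·η for some η.

Suppose the conclusion of the theorem fails. Then each irreducible component of Spec R carries a divisorial valuation ν_j, centred on it, along which η has a pole.

Indeed, if R is normal, this is the definition of a non-canonical singularity. If R is not normal, take a component of the conductor divisor on each component of the normalization. Such divisors exist because a connected Cohen–Macaulay scheme is S₂ and connected in codimension one.

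Put ν = min_j ν_j. It takes values in ℕ on R∖0 and satisfies ν(fg) ≥ ν(f)+ν(g). It is positive on some nonzero element.

Fix L and an isomorphism as in (F1), and define

o_L(v) = max{ν(f) : f has leading form x^v}.

This is finite, because each filtered piece is finite-dimensional. Clearly o_L(u+v) ≥ o_L(u)+o_L(v) whenever u and v share a cone.

The next lemma is a form of valuative independence; compare [BL]. Using Frobenius splitting to control initial ideals is an idea I take from Knutson [Kn].

**Lemma 7.**

1. *If x^v occurs in the leading form of f, then o_L(v) ≥ ν(f).*
2. *For every integer b ≥ 1, o_L(bv) = b·o_L(v).*

*Proof.* We may take L integral. Each assertion involves one finite-dimensional filtered piece. Choose a basis of that piece adapted to both w_L and ν. Spread out all the data and reduce modulo a large prime p, over a perfect field. The basis remains adapted, so the relevant values of o_L do not change.

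Since ℛ is graded Gorenstein, Hom(F_*ℛ,ℛ) has a homogeneous free generator Φ, where F denotes Frobenius. The map Φ(t^{p−1}·) induces a homogeneous generator for ℛ/t. The canonical module of ℛ/t is generated in degree zero. So, after scaling, this generator is the standard splitting: it sends x^u to x^{u/p} if p divides u, and to zero otherwise.

Dehomogenizing gives a generator T of Hom(F_*R,R). It maps {w_L ≤ pa} into {w_L ≤ a} and induces the standard splitting on gr_L R.

Up to multiplication of the input by a unit, T is f ↦ 𝒞(fη)/η, where 𝒞 is the Cartier operator. Let a_j ≤ 0 be the order of η along ν_j as a logarithmic form. The Cartier operator sends logarithmic order m to logarithmic order at least m/p. Thus ν_j(Tf)+a_j ≥ (ν_j(f)+a_j)/p, and therefore

$$\nu(Tf)\ge\nu(f)/p.\tag{3}$$

Choose g with leading form x^v and ν(g) = o_L(v).

For (1), take p larger than all exponents in the leading form of f. Then T(fg^{p−1}) has leading form a nonzero multiple of x^v. By (3), p·o_L(v) ≥ ν(f)+(p−1)o_L(v).

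For (2), let h have leading form x^{bv} and ν(h) = o_L(bv). Then T(hg^{p−b}) has leading form x^v, and (3) gives o_L(bv) ≤ b·o_L(v). The reverse inequality is superadditivity. ∎

### 4.2. Independence of the polarization

By (F2), the inequalities (1−ε)L ≤ L′ ≤ (1+ε)L imply the same inequalities for the weights. So w_L(f) extends continuously to real polarizations, and it always lies in κ_L(Sk(ℤ)).

Call a real polarization L *generic* if κ_L is injective on Sk(ℤ). In that case w_L(f) = κ_L(in_L f) for a unique point in_L f, and we put

o_L(v) = max{ν(f) : in_L f = v}.

For f of bounded weight, in_L f is unchanged by small perturbations of a generic L, including perturbations on a higher model. The same is therefore true of o_L(v) for each fixed v. By rational approximation, o_L is homogeneous and superadditive on the cones of M.

**Lemma 8.** *The function o_L is the same for all generic polarizations of all models.*

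*Proof.* By the preceding paragraph, it suffices to compare two generic polarizations on one sufficiently high model. After blowing up all polar 0-strata, we may assume:

(∗) For any vertices i ≠ j there is a face I, containing neither, such that I∪{j} is a face and I∪{i} is not.

To see this, note that the blow-up adds one new vertex in each old facet.

* If j is old, let I be a suitable new vertex adjacent to j.
* If j is new and i is old, let I be a codimension-one face of j's old facet that avoids i.
* If both are new, let I be an old vertex adjacent to j but not to i.

Fix v₀ and a compact convex set of polarizations with nonempty interior. Fix a number exceeding κ_L(v₀)+2Σκ_i on this set. Only finitely many lattice points ever have weight below that number. The equations κ_L(v) = κ_L(v′) among these points cut the set into finitely many chambers. By continuity of the weights, o_L(v₀) is constant on each chamber.

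It remains to cross a single hyperplane. Take a rational point L₀ on it that lies on no other. Call two lattice points *tied* if they have equal L₀-weight. Choose lifts x_i ∈ R of the generators of gr_{L₀}R, and now write x^v for monomials in these lifts. We claim that, for rational L near L₀ and off the hyperplane,

$$w_L(x_i)=\kappa_L(e_i).\tag{4}$$

Whenever (4) holds, x_i lifts a nonzero multiple of the corresponding generator of gr_L R, since that graded piece is one-dimensional. So w_L(x^v) = κ_L(v) if (4) holds on the support of v.

For untied e_i, (4) follows from continuity. Suppose e_i is tied with v. Then v_i = 0, and v−e_i is a primitive normal vector to the hyperplane. This determines v. Either v = e_j, and i and j are the only tied vertices, or v is not a vertex, and i is the only tied vertex. On the plane spanned by x_i and x^v, the weight w_L takes exactly the two values κ_L(e_i) and κ_L(v).

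Suppose κ_L(e_i) is the smaller value, attained by y = a·x_i+b·x^v. Choose u, supported on untied vertices, so that u and v share a cone but u and e_i do not. If v = e_j, use (∗). Otherwise take the sum of the vertices of a facet that contains the support of v and omits i.

If b ≠ 0, then y·x^u equals b·x^{u+v} plus terms of lower L₀-weight. Its L-weight is then κ_L(u+v). When v is not a vertex, this holds because u+v is supported on untied vertices. When v = e_j, it holds because u+e_j is tied with no other point of Sk(ℤ).

But multiplicativity bounds this weight by κ_L(u)+κ_L(e_i), which is smaller. So b = 0, and (4) holds.

Suppose instead that κ_L(v) is the smaller value. Then x^v attains it, either because its support is untied or by the previous argument applied to e_j. So x_i has the larger value. This proves (4).

By continuity, w_L(x^v) = κ_L(v) for all v and all real L near L₀. For generic such L and f of bounded weight, in_L f is therefore the κ_L-largest exponent in the L₀-leading form of f. Lemma 7(1) now gives o_L(v₀) = o_{L₀}(v₀) on both sides of the hyperplane. ∎

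### 4.3. Proof of Theorem 6

Write o for the common function of Lemma 8. It is ℕ-valued, homogeneous, and superadditive on every cone of every model. It therefore extends to a concave function on the interior of each maximal cone.

At an interior lattice point v, its right derivative in the direction e_i is

lim_{b→∞} (o(bv+e_i) − o(bv)),

which is a nonnegative integer. Taking limits, the gradient of o lies in ℕⁿ wherever it exists. A homogeneous concave function is the infimum of the linear forms given by its gradients. By Dickson's lemma, finitely many of them suffice. So o is piecewise linear on the interior of each maximal cone.

Fix a minimal model, and extend these functions continuously to its closed maximal cones. By Lemma 2, the extensions from the two sides of a wall agree on a dense subset of the wall, hence on all of it. By (c), the maximal cones containing any given face are connected through walls containing that face. So the extensions glue to a PL function −ψ ≥ 0.

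The function ψ agrees with −o on a dense open set, so it is convex on every maximal cone of every model. By Theorem 5, ψ = 0.

On the other hand, some f ≠ 0 has ν(f) ≥ 1, so o(v) ≥ 1 for some v. Add to v an interior lattice point of a maximal cone containing v. This gives an interior point where o ≥ 1, a contradiction. ∎

**Remark.** Theorem 6 is not specific to Floer theory. Suppose an algebra has a basis θ_v indexed by Sk(ℤ). Suppose also that, for every polarized model, θ_uθ_v is the Stanley–Reisner product plus terms of weight less than κ_L(u)+κ_L(v). Then (F1) and (F2) hold for the weights defined by this basis. This is the shape of the enumerative product in [KWY] when all curve-class variables are set to 1.

## 5. Proof of Theorem A

We may take k = ℂ, because SH⁰(X;k) = SH⁰(X;ℚ)⊗k. We may also take n ≥ 3. Indeed, SH^*(X) vanishes in negative degrees [GP]. So by the Künneth formula, replacing X by X×(ℂ*)² replaces Y by Y×𝔾_m².

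It remains to construct filtrations satisfying (F1) and (F2).

For a Liouville domain V and f ∈ SH^*(V), let c_V(f) be the infimum of the slopes at which f is represented in Hamiltonian Floer cohomology. We use three standard properties [Vi, S].

* The number c_V scales linearly with the Liouville form.
* It is unchanged by deformations of the form that are fixed near ∂V.
* Viterbo transfer to an exactly embedded subdomain is a ring map and does not increase it.

For a polarized model, let h_L be a strictly plurisubharmonic potential with logarithmic poles along L. Let θ_L be its Liouville form, normalized so that its period around D_i tends to −κ_i. The large sublevel sets of h_L compute SH^*(X).

These identifications are canonical. Take a large sublevel set for one potential and a much larger one for another. The strictly plurisubharmonic functions having both boundaries as regular levels form a nonempty convex set. They therefore define a canonical transfer map, which is an isomorphism by interleaving. Put

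$$w_L(f)=\lim_{r\to\infty}c_{\{h_L\le r\}}(f).$$

**Proof of (F2).** Homogeneity is clear. If L ≤ L′, then (1+ε)h_{L′}−h_L tends to +∞ at infinity. For a large constant C, take a regularized maximum of h_L and (1+ε)h_{L′}−C. It equals the first function on a given sublevel set of h_L, and equals the second outside a compact set. The three properties above give w_L ≤ (1+ε)w_{L′}. Now let ε → 0.

**Proof of (F1).** Every model is a log nef pair in the sense of [P]. Pomerleano [P, Corollary 4.22] proves (F1) for the filtration of [GP]. That filtration is the limit of the action filtrations of Liouville domains exhausting (X,θ), where θ is a regularized Liouville form [GP, Remark 2.20], [P, §§2.2, 4.1]. By interleaving the two exhaustions, it suffices to find an exact symplectomorphism (X,θ_L) → (X,θ) isotopic to the identity. Compare [Mc, §5] for the argument that follows.

By construction, dθ is the endpoint of a family of symplectic forms ω_t = dθ_L+dβ_t on M for which all strata are symplectic. The closed form θ−θ_L−β₁ has zero periods on small meridians, so its class extends to M. After adjusting β_t by closed forms, we may assume that this form is exact.

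We correct the Moser vector field ξ of this family by Hamiltonian fields, so that it becomes Lipschitz and tangent to every stratum. Its flow then preserves X and gives the required isotopy.

Let δ_j be a regularized distance to the strata of codimension greater than j, with δ_n = 1. Argue by descending induction on j. Assume that ξ is Lipschitz, is tangent to those strata, and is smooth away from them with

|∇^m ξ| = O(δ_j^{1−m}) for m ≥ 1.

Along an open stratum S of codimension j, the symplectic normal component of ξ is then O(δ_j). On a tubular neighbourhood of S, take the fibrewise linear function whose Hamiltonian field cancels this component. Cut it off at distance εδ_j from S. For small ε, the supports for different S are disjoint.

The resulting function H satisfies |∇^m H| = O(δ_j^{2−m}). Adding its Hamiltonian field keeps ξ Lipschitz, leaves it unchanged on the deeper strata, and makes it tangent to the strata of codimension j. The derivative bounds persist, because δ_{j−1} = O(δ_j). This completes the induction.

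Theorem A now follows from Theorem 6. ∎

## 6. Proof of Theorem B

Let (M,D) be a positive Calabi–Yau pair. After blowing up strata, we may assume that it is a model. We use the following results.

* **(W1)** Perf 𝒲(X) is generated by the cocores of a Weinstein presentation. It is smooth and n-Calabi–Yau over k, and its Hochschild cohomology is SH^*(X) [G, GPS]; see [P, §5.1].
* **(W2)** It has an R-linear dg model realizing R = HH⁰, and all total morphism spaces are finite R-modules [P, Theorem 1.1 and §5.4].
* **(W3)** After a Hamiltonian isotopy of two branes Λ₀ and Λ₁, their wrapped complex has a filtration whose spectral sequence consists of graded k[Δ_M]-modules. Its first page is finitely generated [P, §4.4].

We also need the description of the chords in (W3), from the same section of [P]. Apart from finitely many chords, they form finitely many families indexed by winding vectors v ∈ ℕ^I, for strata D_I. Their weights are κ_L(v)+O(1). At a 0-stratum with small torus T, there is one family for each pair of points a_i ∈ Λ_i∩T. In action-angle coordinates, Λ_i is {angle = a_i} near a_i, and the Hamiltonian is a convex function of the actions, nondegenerate at the chords.

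By Theorem A, R has a fraction field 𝕂.

**Lemma 9.** *Up to a sign depending only on n,*

$$\sum_j(-1)^j\dim_{\mathbb K}\bigl(WF^j(\Lambda_0,\Lambda_1)\otimes_R\mathbb K\bigr)=\pm(\Lambda_0\cdot\gamma)(\Lambda_1\cdot\gamma).$$

*Proof.* For a finite graded k[Δ_M]-module E, put

e(E) = lim_{a→∞} a^{−n} dim E_{≤a}.

This is additive in exact sequences and invariant under shifts of weight. So Σ(−1)^j e(E_r^j) does not depend on the page r.

The spectral sequence stabilizes by noetherianity. Its limit gr WF^j is finitely generated over gr R. Since R is a domain, e(gr WF^j) equals the rank of WF^j times e(k[Δ_M]).

On the first page we compute the same alternating sum by counting chords with signs. Families with |I| < n contribute O(a^{n−1}) chords and can be ignored.

At a 0-stratum, the sign of a chord is the intersection sign of Λ₁ with the time-one image of Λ₀. The flow is a shear by a definite Hessian. So, up to a universal sign, this is the product of the intersection signs of Λ₀ and Λ₁ with T at a₀ and a₁. Summing over the pairs (a₀,a₁) gives ±(Λ₀·T)(Λ₁·T).

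The tori of adjacent 0-strata are isotopic along the 1-stratum joining them, so every T has class ±γ. Summing over the maximal cones gives ±(Λ₀·γ)(Λ₁·γ)·e(k[Δ_M]). ∎

The next proposition adapts the classical trace-form criterion for separability. Its hypothesis χ ≠ 0 plays the role of the nonvanishing top polyvector in [B]. All functors are derived.

**Proposition 10.** *Let B be a smooth k-domain of dimension n with ω_B ≅ B. Let A be a dg B-algebra that is perfect over B, with Euler characteristic χ ≠ 0. Suppose that A is smooth and n-Calabi–Yau over k, and that B → HH⁰(A/k) is an isomorphism. Then A is a derived Azumaya algebra over B.*

*Proof.* Put A^e = A⊗_kA^{op}, A^! = Hom_{A^e}(A,A⊗_kA) and A^∨ = Hom_B(A,B).

*Step 1: duality.* Since A is perfect over A^e and over B, we have the standard chain of isomorphisms (compare [Gi, §7.2])

$$\begin{aligned}A^!\otimes_AA^\vee&\cong\operatorname{Hom}_{A^e}(A,A\otimes_kA^\vee)\\&\cong\operatorname{Hom}_{A\otimes_kB}(A,A\otimes_kB)\\&\cong A\otimes_B\operatorname{Hom}_{B\otimes_kB}(B,B\otimes_kB)\\&\cong A[-n].\end{aligned}$$

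The second is adjunction and the third is base change. The last uses smoothness of B and triviality of ω_B. All four respect the two remaining A-actions. As A^! ≅ A[−n], we obtain an isomorphism ι: A → A^∨ of A^e-modules.

*Step 2: the trace form is nondegenerate.* The supertrace of the regular representation is a map HH_*(A/B) → B. Equivalently, it is a map tr: A → A^∨ of modules over Q = A⊗_BA^{op}.

Since HH⁰(A/k) = B, we have tr = c·ι as maps of A^e-modules, for some c ∈ B. Evaluating at the unit in both arguments gives

χ = c·ι(1)(1) in B.

The left side is a nonzero integer, so c is a unit. Thus tr is an isomorphism.

*Step 3: the fibres are semisimple.* Let H be the cohomology algebra of the fibre of A over any field. The form (a,b) ↦ str(ab) on H is nondegenerate. The radical of H is nilpotent, so it lies in the kernel of this form. Hence H is graded semisimple. It is nonzero because χ ≠ 0.

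A finite-dimensional ℤ-graded division algebra is concentrated in degree zero. Splitting idempotents therefore shows that the fibre is derived Morita equivalent to a product of ordinary division algebras. A geometric fibre is derived Morita equivalent to a product of r ≥ 1 copies of the field.

*Step 4: there is only one factor.* Dualize the multiplication μ: A⊗_BA → A using tr. This gives a Q-linear map δ: A → A⊗_BA.

In a symmetric Frobenius algebra, the Frobenius functional applied to a·μδ(1) is the regular supertrace of a. Here the Frobenius functional is itself the regular supertrace. So μδ is the identity on every H, and is therefore an isomorphism. Thus A is a retract of the free Q-module.

It follows that Z = Hom_Q(A,A) is perfect over B and commutes with base change. Its geometric fibres have dimension r and lie in degree zero. So Z is a vector bundle, and r is constant.

The generic fibre of Z is the centre of a product of division algebras. This centre also equals HH⁰((A⊗_B Frac B)/k). Hochschild cohomology of a smooth algebra commutes with central localization, so the centre is Frac B. Hence r = 1.

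Every geometric fibre of A is now the endomorphism algebra of a nonzero graded vector space. So A⊗_BA^{op} → End_B(A) is an isomorphism on all fibres, and A is Azumaya. ∎

**Proof of Theorem B.** The classes of the cocores generate Hⁿ(X;ℤ). So there is a finite direct sum G of shifts of cocores, with every cocore occurring, whose total intersection number with γ is d.

Put A = End(G), an R-linear dg algebra. Then Perf 𝒲(X) = Perf A. By Lemma 9, A has generic Euler characteristic ±d² ≠ 0.

Let B = R[1/f] be smooth. By (W2), A⊗_RB is perfect over B. Smoothness, the Calabi–Yau property and the identification of HH⁰ all pass to this central localization. Proposition 10 shows that A is a derived Azumaya algebra on Y°.

By Toën [T], derived Azumaya algebras are classified up to Morita equivalence by classes in H²_ét(Y°,𝔾_m) × H¹_ét(Y°,ℤ), and their module categories are the corresponding twisted derived categories. The second group vanishes because Y° is normal. This gives the class α and the stated equivalence.

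At the generic point, G corresponds to a graded vector space over the division algebra representing α. If its Euler characteristic is m, then A has Euler characteristic m²·ind(α)². So ind(α) divides d. Finally, Br(Y°) injects into Br(𝕂), so d = 1 forces α = 0. ∎

### Remarks

1. The open set Y° is the largest one on which A is Azumaya. If A is Azumaya near a closed point y, then A⊗_R k(y) is finite-dimensional, hence perfect over the smooth algebra A. So it is perfect over R. It has a shift of k(y) as a summand, so y is a regular point.

2. Suppose X is the union of an open torus, on which Ω is the standard form, and a smooth divisor E with H^{n−1}(E;ℤ) = 0. Then the Gysin sequence gives d = 1. This applies when E is a disjoint union of affine-line bundles over smooth affine varieties, as in toric models with disjoint smooth centres.

## References

[B] N. Budur, *Loops and mirrors*, arXiv:2611.14110.

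[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, Cambridge University Press.

[BL] H. Blum, Y. Liu, *Valuative independence for Calabi–Yau varieties*, arXiv:2604.27890.

[G] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.

[Gi] V. Ginzburg, *Calabi–Yau algebras*, arXiv:math/0612139.

[GL] B. Gammage, I. Le, *Mirror symmetry for truncated cluster varieties*, arXiv:2103.12232.

[GP] S. Ganatra, D. Pomerleano, *Symplectic cohomology rings of affine varieties in the topological limit*, arXiv:1811.03609.

[GPS] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).

[HK] P. Hacking, A. Keating, *Homological mirror symmetry for log Calabi–Yau surfaces*, Geom. Topol. 26 (2022).

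[HS] M. Hu, V. Shende, *Sinks and mirrors*, arXiv:2611.11660; *Ice and mirrors*, arXiv:2611.21484.

[K] J. Kollár, *Singularities of the minimal model program*, Cambridge University Press, 2013.

[Kn] A. Knutson, *Frobenius splitting, point-counting, and degeneration*, arXiv:0911.4941.

[KWY] S. Keel, L. White, T. Y. Yu, *Log Calabi–Yau mirror symmetry and non-archimedean disks*, arXiv:2411.04067.

[KX] J. Kollár, C. Xu, *The dual complex of Calabi–Yau pairs*, Invent. Math. 205 (2016).

[Ma] T. Mandel, *Tropical theta functions and log Calabi–Yau surfaces*, arXiv:1407.5901.

[Mc] M. McLean, *The growth rate of symplectic homology and affine varieties*, arXiv:1011.2542.

[NXY] J. Nicaise, C. Xu, T. Y. Yu, *The non-archimedean SYZ fibration*, Compos. Math. 155 (2019).

[P] D. Pomerleano, *Intrinsic mirror symmetry and categorical crepant resolutions*, arXiv preprint, 2021.

[S] P. Seidel, *A biased view of symplectic cohomology*, arXiv:0704.2055.

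[T] B. Toën, *Derived Azumaya algebras and generators for twisted derived categories*, Invent. Math. 189 (2012).

[V] U. Varolgunes, *Homological mirror symmetry for affine log Calabi–Yau surfaces*, arXiv:2608.13779.

[Vi] C. Viterbo, *Functors and computations in Floer homology with applications, I*, Geom. Funct. Anal. 9 (1999).
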